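# Minimax rates for optimal transport maps without regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the minimax rate for estimating a Brenier map from $n$ samples when the target is an arbitrary measure on a ball in $\mathbb R^d$, $d\ge2$. The loss is squared $L^2$ error, and nothing is assumed about the map. If the source is known and uniform on a convex body, or more generally log-concave and bounded below there, the rate is $n^{-\min\{1/2,\,2/(d+1)\}}$. If the source density is only bounded above and below, the worst-case rate is $n^{-1/d}$, whether or not the source is known. Plug-in estimators without tuning parameters attain both rates.

## 1. Introduction

Let $d\ge2$, let $\Omega\subset\mathbb R^d$ be a convex body, and let $B$ be the closed unit ball. Let $\mathcal P_\Lambda$ be the set of probability measures on $\Omega$ with density $\Lambda^{-1}\le p\le\Lambda$. Let $\mathcal Q$ be the set of **all** probability measures on $B$.

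For $P\in\mathcal P_\Lambda$ and $Q\in\mathcal Q$, the Brenier map $T_{P,Q}$ is the unique gradient of a convex function pushing $P$ to $Q$. Given i.i.d. $Y_1,\dots,Y_n\sim Q$, with empirical measure $Q_n$, define
$$
\mathcal R_n(P)=\inf_{\hat T}\ \sup_{Q\in\mathcal Q}\ \mathbb E\|\hat T-T_{P,Q}\|_{L^2(P)}^2 .
$$
Here the estimator may use $P$. In the two-sample problem it sees only an independent sample of size $n'$ from $P$, with empirical measure $P_{n'}$.

### Previous results

The minimax theory of Hütter and Rigollet [HR], Manole et al. [MBNW], and Divol, Niles-Weed and Pooladian [DNP] assumes that the map is at least locally Lipschitz. This fails whenever the support of $Q$ is disconnected, and it can fail when the support is nonconvex. For targets with a fixed number of atoms, Pooladian, Divol and Niles-Weed [PDN] found the rate $n^{-1/2}$. The general problem is discussed in [BMW, §4.6]. These works give the lower bound $n^{-\min\{1/2,\,2/d\}}$.

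Upper bounds for general targets have come from stability inequalities, such as that of Delalande and Mérigot [DM]. Their sharp forms are now known.

- Mérigot [M] proved $\|T_{P,Q}-T_{P,Q'}\|_{L^2(P)}\lesssim W_1(Q,Q')^{1/4}$.
- The bound $W_2(Q,Q')^{1/3}$ holds for uniform sources [O] and for log-concave sources on convex bodies [LM, R].
- Cazelles, Pauwels and Portales [CPP] obtained an $L^1$ rate of roughly $n^{-1/(4d)}$ in the two-sample problem, and left its optimality open.

The best bound we can extract from this literature is $n^{-\min\{1/4,\,1/d\}}$, up to logarithms. It combines the duality-gap inequality behind the exponent $1/4$ with the empirical process bound for convex functions in [CRLVP]. The known upper and lower exponents thus differ by a factor of two in every dimension.

### New results

Put $\varepsilon_n=n^{-\min\{1/2,\,2/(d+1)\}}$, for $n\ge2$. Constants $c,C>0$ depend only on $\Omega$ and $\Lambda$.

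**Theorem 1.** *If $P\in\mathcal P_\Lambda$ is log-concave, then*
$$
c\,\varepsilon_n\le\mathcal R_n(P)\le\sup_{Q\in\mathcal Q}\mathbb E\|T_{P,Q_n}-T_{P,Q}\|_{L^2(P)}^2\le C\varepsilon_n(\log n)^{4+d/2}.
$$
*The lower bound holds for every $P\in\mathcal P_\Lambda$.*

So for $d\le3$, an arbitrary target is no harder than a target with two atoms, up to logarithms. For $d\ge4$, dropping all regularity only changes the Lipschitz rate $n^{-2/d}$ to $n^{-2/(d+1)}$.

For two samples, let $\hat T_{n',n}=\nabla\hat\phi$, where $\hat\phi(x)=\max_j(x\cdot Y_j-\hat\psi_j)$ and $\hat\psi$ is any optimal dual vector for the transport from $P_{n'}$ to $Q_n$. This is the estimator of [CPP]. It minimizes the empirical semi-dual of [DNP] over all convex potentials.

**Theorem 2.** *(a) For all $P\in\mathcal P_\Lambda$ and $Q\in\mathcal Q$,*
$$
\mathbb E\|\hat T_{n,n}-T_{P,Q}\|^2_{L^2(P)}\le Cn^{-1/d}(\log n)^{3/4}.
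$$
*The same bound holds for $T_{P,Q_n}$.*

*(b) Let $\Omega=[0,1]^d$ and $\Lambda>1$. For every large $n$ there is $P\in\mathcal P_\Lambda$, depending on $n$, with*
$$\mathcal R_n(P)\ge c\,n^{-1/d}/\log n .$$

The exponent in (a) is new for $d=2,3$, and that in (b) is new for all $d\ge3$.

The aim of [DNP] was to control estimation rates by metric entropy and a Poincaré constant, as in regression. Theorems 1 and 2 show that these quantities cannot determine the minimax rate in general. The uniform source and the source in (b) have the same class of maps, equivalent $L^2$ norms and comparable Poincaré constants. For $d\ge3$ their rates have different exponents.

**Corollary 3.** *If $P\in\mathcal P_\Lambda$ is log-concave and $n'\ge n^{2d/(d+1)}$, then $\hat T_{n',n}$ also satisfies the upper bound of Theorem 1.*

We have not optimized the logarithms. We do not treat Gaussian sources, or determine the rate for an unknown log-concave source when $n'=n$ and $d\ge3$.

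### Method

We interpolate linearly between $Q$ and $Q_n$, as in [MDC]. We test against a solution $g$ of the linearized Monge–Ampère equation, as is done for smooth maps in [GMS]. Here the equation has no uniform ellipticity.

The main new step is a substitute for elliptic regularity (Lemma 6). For each $s\in(0,1]$, outside a set of mass $O(s)$, the function $sg$ is a difference of two Lipschitz convex functions. The proof combines partial balayage, a contact-set argument of Alexandrov–Bakelman–Pucci type, and the log-concavity of cell masses. A localized entropy bound (Lemma 8) then produces the exponent $2/(d+1)$.

## 2. Linearization

We write $|A|$ for Lebesgue measure and $\nu f=\int f\,d\nu$. For probability vectors, $\mathrm{TV}(q,q')=\sum_i(q_i-q'_i)_+$.

Every $T_{P,Q}$ is the gradient of a convex 1-Lipschitz function on $\mathbb R^d$. We use the standard qualitative stability: if $P^k\to P$ and $Q^k\to Q$ weakly, with sources in a fixed class $\mathcal P_\Lambda$, then $T_{P^k,Q^k}\to T_{P,Q}$ a.e. on $\Omega$.

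For the upper bound in Theorem 1 we may therefore assume that **$p$ is log-concave and Lipschitz on $\Omega$, and $Q$ is finitely supported**. Indeed, approximate $-\log p$ by its convex Lipschitz envelopes, which after normalization replaces $\Lambda$ by at most $\Lambda^2$. Round $Q$ and the samples to finer and finer finite nets of $B$, and use bounded convergence. These assumptions remain in force through Section 5.

Let $y_1,\dots,y_N$ be the atoms of $Q$. We identify vectors in $\mathbb R^N$ with functions or measures on these points. For $\psi\in\mathbb R^N$ set
$$
\phi_\psi(x)=\max_i(x\cdot y_i-\psi_i),\qquad V_i(\psi)=\{x\in\Omega:\phi_\psi(x)=x\cdot y_i-\psi_i\},\qquad G_i(\psi)=P(V_i(\psi)).
$$
Thus $G(\psi)=(\nabla\phi_\psi)_\#P$.

By [KMT, Theorems 1.3 and 4.1], $G$ is $C^1$ on the open set where all $G_i>0$. Its differential is the graph Laplacian
$$
(Lg)_i=\sum_{j\ne i}w_{ij}(g_j-g_i),\qquad w_{ij}=\frac1{|y_i-y_j|}\int_{V_i\cap V_j}p\,d\mathcal H^{d-1}.
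$$
The graph is connected because $\Omega$ is convex. So the kernel of $L$ consists of the constants, and its range of the vectors with sum zero.

With $\|\cdot\|_1$ the unweighted $\ell^1$ norm, we have $\|Lg\|_1=2\sum_i(Lg)_{i,+}=2\sum_i(Lg)_{i,-}$. Moreover,
$$
v\ge g,\ \text{ and }\ (Lv)_i\ge0\text{ whenever }v_i>g_i\quad\Longrightarrow\quad\|Lv\|_1\le\|Lg\|_1. \tag{1}
$$
Indeed, $(Lv)_i\ge(Lg)_i$ wherever $v_i=g_i$, so $(Lv)_-\le(Lg)_-$ everywhere. In particular, truncating $g$ from below, or by symmetry from above, does not increase $\|Lg\|_1$.

Call a smooth vector field $F$ *admissible* if it has compact support in the interior of $\Omega$, $|F|\le1$, and $\|\operatorname{div}F\|_{L^1}\le1$.

**Lemma 4.** *If $u=\phi_1-\phi_0$ with $\phi_0,\phi_1$ convex and 1-Lipschitz on $\mathbb R^d$, then*
$$\int_\Omega|\nabla u|^2\le C\sup_{F\text{ admissible}}\int_\Omega F\cdot\nabla u .$$

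*Proof.* Let $u_k$ be mollifications of $u$. Choose smooth cutoffs $0\le\zeta_k\le1$, compactly supported in the interior of $\Omega$, with $\zeta_k\to1$ a.e. on $\Omega$ and $\|\nabla\zeta_k\|_{L^1}\le C$. A smooth convex 1-Lipschitz function $\phi$ satisfies $\int_\Omega|\Delta\phi|\le\mathcal H^{d-1}(\partial\Omega)$. Hence $\zeta_k\nabla u_k/C$ is admissible. Let $k\to\infty$. ∎

**Lemma 5.** *Suppose $q=G(\psi)$ has positive entries and $F$ is admissible. There is a solution $g$ of $(Lg)_i=\int_{V_i}\operatorname{div}F$ such that $\|Lg\|_1\le1$ and*
$$
\sum_iq_i(|g_i|-b)_+\le Ce^{-cb}\qquad\text{for all }b\ge0 .
$$

*Proof.* The right-hand sides sum to zero, so a solution exists, and $\|Lg\|_1\le1$. Normalize $g$ to have median zero under $q$.

Let $a_{ij}=\mathcal H^{d-1}(V_i\cap V_j)$. For a set $A$ of indices put $V_A=\bigcup_{i\in A}V_i$ and
$$
\pi(A)=\sum_{i\in A,\,j\notin A}a_{ij},\qquad \sigma(A)=\sum_{\{i,j\}\cap A\ne\emptyset}a_{ij}|y_i-y_j| .
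$$
The outer normal of $V_i$ on $V_i\cap V_j$ is $(y_j-y_i)/|y_j-y_i|$. The constant field $y_i$ has zero total flux through $\partial V_i$. Summing over $i\in A$ gives
$$
\sum_{\{i,j\}\subset A}a_{ij}|y_i-y_j|\le\pi(A)+\mathcal H^{d-1}(V_A\cap\partial\Omega).
$$
Taking all indices shows that $\sigma\le C$. If $q(A)\le1/2$, the Poincaré and trace inequalities in $BV$, applied to $\mathbf 1_{V_A}$, bound both $q(A)$ and $\mathcal H^{d-1}(V_A\cap\partial\Omega)$ by $C\pi(A)$. Therefore
$$
q(A)+\sigma(A)\le C\pi(A)\qquad\text{if }q(A)\le1/2. \tag{2}
$$

For $b\ge0$ put $A_b=\{g>b\}$, $k=(g-b)_+$, and
$$\Theta(b)=\sum_{\{i,j\}}a_{ij}|k_i-k_j|=\int_b^\infty\pi(A_r)\,dr .$$
By the divergence theorem and $|F|\le1$,
$$
\sum_{\{i,j\}}w_{ij}(k_i-k_j)^2\le\sum_{\{i,j\}}w_{ij}(k_i-k_j)(g_i-g_j)=-\sum_ik_i\int_{V_i}\operatorname{div}F\le\Theta(b).
$$
Cauchy–Schwarz now gives $\Theta(b)^2\le\Lambda\Theta(b)\sigma(A_b)$. Hence $\Theta(0)\le C$. By (2), also $\Theta(b)\le-C\Theta'(b)$ for a.e. $b\ge0$, so $\Theta(b)\le Ce^{-cb}$.

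Finally, (2) gives $\sum_iq_ik_i=\int_b^\infty q(A_r)\,dr\le C\Theta(b)$. The same argument applies to $-g$. ∎

## 3. A substitute for elliptic regularity

In Sections 3 and 4, $\phi^*(y)=\sup_{x\in\Omega}(x\cdot y-\phi(x))$. Call $\chi\in\mathbb R^N$ *tight* if all cells $V_i(\chi)$ are nonempty. In that case $\chi_i=\phi_\chi^*(y_i)$ for all $i$.

For each $i$, the set $\{(x,\chi):x\in V_i(\chi)\}$ is convex. So the tight vectors form a convex set, and by Prékopa's theorem **each $G_i$ is log-concave on $\mathbb R^N$**. This is our only use of the log-concavity of $p$.

Fix $\psi$ with $q=G(\psi)>0$, and let $L$ be the differential of $G$ at $\psi$.

**Lemma 6.** *Let $\|g\|_\infty\le1$ and $\|Lg\|_1\le1$. For each $s\in(0,1]$ there is a vector $\gamma^s$ such that $\psi+s\gamma^s$ is tight and*
$$
\|\gamma^s\|_\infty\le1,\qquad q(\gamma^s\ne g)\le2s,\qquad \mathrm{TV}\big(G(\psi+s\gamma^s),q\big)\le s .
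$$

*Proof.* Let $v$ minimize $\sum_iv_i$ over the compact set $\{v:g\le v\le1,\ sLv\le q\}$, which contains the constant vector $1$.

If $v_i>g_i$, then $s(Lv)_i=q_i$. Otherwise we could lower $v_i$ slightly, since this does not increase $(Lv)_j$ for $j\ne i$. By (1), $\sum_i(Lv)_{i,+}\le1/2$. It follows that $q(v\ne g)\le s/2$.

The concave function $\log G_i$ lies below its tangent at $\psi$. Since $e^a-1\le2a_+$ for $a\le1$,
$$
G_i(\psi+sv)\le q_i\exp\!\big(s(Lv)_i/q_i\big)\le q_i+2s(Lv)_{i,+}.
$$
Summing gives $\mathrm{TV}(G(\psi+sv),q)\le s$. Both vectors have total mass one, so the set $Z=\{i:G_i(\psi+sv)=0\}$ has $q(Z)\le s$.

Put $\chi_i=\phi_{\psi+sv}^*(y_i)$. Then $\phi_\chi=\phi_{\psi+sv}$ on $\Omega$, the vector $\chi$ is tight, and $\chi_i=\psi_i+sv_i$ for $i\notin Z$. Conjugation is a contraction in the supremum norm and $\psi$ is tight, so $\|\chi-\psi\|_\infty\le s$. Take $\gamma^s=(\chi-\psi)/s$. ∎

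The conclusions also hold for $s=2$ with $\gamma^2=0$.

Let $\mathcal D_s$ be the class of functions $\phi_1^*-\phi_2^*$ on $B$, where $\phi_1,\phi_2$ are convex and 1-Lipschitz on $\Omega$ and
$$
\|\phi_1-\phi_2\|_\infty\le2s,\qquad|\{\phi_1\ne\phi_2\}|\le15\Lambda s .
$$
This class does not depend on $\psi$ or on the atoms.

**Lemma 7.** *For $s\in\{1,\frac12,\frac14,\dots\}$ there is $h\in\mathcal D_s$ with $h(y_i)=s(\gamma_i^s-\gamma_i^{2s})$ for all $i$, and $q(h\ne0)\le6s$.*

*Proof.* Let $\chi=\psi+s\gamma^s$, $\chi'=\psi+s\gamma^{2s}$ and $A=\{\chi\ne\chi'\}$. Then $q(A)\le6s$.

The vector $\chi'$ is the midpoint of $\psi$ and $\psi+2s\gamma^{2s}$. So it is tight, and log-concavity gives $G_i(\chi')\ge\min\{q_i,G_i(\psi+2s\gamma^{2s})\}$. Hence $\mathrm{TV}(G(\chi'),q)\le2s$.

If $\phi_\chi(x)>\phi_{\chi'}(x)$, then $x\in V_i(\chi)$ for some $i\in A$, and symmetrically. Therefore
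$$P(\phi_\chi\ne\phi_{\chi'})\le G(\chi)(A)+G(\chi')(A)\le7s+8s .$$
Take $h=\phi_\chi^*-\phi_{\chi'}^*$. ∎

## 4. A localized entropy bound

By Bronshtein's theorem, bounded Lipschitz convex functions have metric entropy of order $\delta^{-d/2}$. For $\mathcal D_s$ we gain a factor $\sqrt s$. This parallels the area-sensitive polytope approximation of [AFM]. Our proof uses the self-concordance of the log-Laplace transform, as in [BE].

**Lemma 8.** *For $0<\delta\le s\le1$, there is a family of Borel functions approximating every member of $\mathcal D_s$ uniformly within $\delta$, with log-cardinality at most*
$$C\sqrt s\,\delta^{-d/2}\log^d(e/\delta).$$

*Proof.* With $\phi_0=\max(\phi_1,\phi_2)$ we have $\phi_1^*-\phi_2^*=(\phi_1^*-\phi_0^*)-(\phi_2^*-\phi_0^*)$. So it suffices to approximate $h=f_1-f_0\ge0$ within $\delta/2$, where $f_j=\phi_j^*$.

Let $f=(f_0+f_1)/2$. Its Legendre transform $\varphi$ over $\mathbb R^d$ is infinite outside $\Omega$ and satisfies $\phi_1\le\varphi\le\phi_0$ on $\Omega$. Fix $\tau\in(0,s]$, and put $\eta=C_1\tau\log(e/\tau)$ for a large constant $C_1\ge8$.

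*Step 1: smoothing.* For $|y|\le2$, the concave function $\theta_y(x)=x\cdot y-\varphi(x)$ has maximum $f(y)$ and oscillation at most $C$ on $\Omega$. Define
$$
\Phi_0(y)=\log\Big(\frac1{|\Omega|}\int_\Omega e^{\theta_y(x)/\tau}dx\Big),\qquad\Phi(y)=\Phi_0(y)+\frac{|y|^2}2,\qquad H=\nabla^2\Phi .
$$
If $x_*$ maximizes $\theta_y$, then $\theta_y\ge f(y)-C\tau$ on $(1-\tau)x_*+\tau\Omega$. Consequently $f-\eta\le\tau\Phi_0\le f$ and $|\tau\Phi-f|\le\eta$ on $2B$.

Let $X$ have the log-concave density proportional to $e^{\theta_y/\tau}$ on $\Omega$, and let $\bar x=\mathbb EX$. Then
$$\tau\nabla\Phi(y)=\bar x+\tau y,\qquad H(y)=\tau^{-2}\operatorname{Cov}(X)+I .$$
By Jensen's inequality and nonnegativity of relative entropy,
$$\theta_y(\bar x)\ge\mathbb E\theta_y(X)\ge\tau\Phi_0(y)\ge f(y)-\eta .$$

*Step 2: a volume bound.* Let $U=\{y\in2B:h(y)>3\eta\}$. For $y\in U$,
$$
\phi_0(\bar x)-\phi_1(\bar x)\ge\bar x\cdot y-f_0(y)-\varphi(\bar x)\ge h(y)/2-\eta>4\tau .
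$$
Since $\phi_0-\phi_1$ is 2-Lipschitz, the point $\tau\nabla\Phi(y)$ lies in $\{\phi_0\ne\phi_1\}$ or in $(\Omega+2\tau B)\setminus\Omega$. These sets have volume at most $Cs$. As $\nabla\Phi$ is injective, $\int_U\det H\le Cs\tau^{-d}$. Cauchy–Schwarz gives
$$
\int_U\sqrt{\det H}\le C\sqrt s\,\tau^{-d/2}. \tag{3}
$$

*Step 3: ellipsoids on which $h$ is nearly affine.* Moment comparison for log-concave random variables gives
$$|D^3\Phi(y)[v,v,v]|=\tau^{-3}\big|\mathbb E(v\cdot(X-\bar x))^3\big|\le C\,(v^\top H(y)v)^{3/2}.$$
Put $E(y,r)=\{z:(z-y)^\top H(y)(z-y)\le r^2\}$. By the basic property of self-concordant functions [NN, Theorem 2.1.1], there is a constant $r\in(0,1]$ such that
$$
\tfrac12H(y)\preceq H(z)\preceq2H(y)\qquad\text{for }z\in E(y,r). \tag{4}
$$

Let $y\in B$, so that $E(y,r)\subset2B$. Let $\ell_j$ be an affine function supporting $f_j$ at $y$. For $z\in E(y,r)$, convexity, Step 1 and (4) give
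$$
0\le f_j(z)-\ell_j(z)\le f_j(z)+f_j(2y-z)-2f_j(y)\le2\big(f(z)+f(2y-z)-2f(y)\big)\le9\eta .
$$
Thus $\ell^y=\ell_1-\ell_0$ satisfies $\ell^y(y)=h(y)$ and $|h-\ell^y|\le9\eta$ on $E(y,r)$.

*Step 4: covering.* Choose a maximal disjoint family of ellipsoids $E(z_k,r/4)$ with centers in $\{y\in B:h(y)>12\eta\}$. On at least half of each one we have $\ell^{z_k}\ge h(z_k)$, and that half lies in $U$. By (4), each ellipsoid contributes at least $c$ to (3). So there are at most $M=C\sqrt s\,\tau^{-d/2}$ of them.

If $E(y,r/4)$ meets $E(z_k,r/4)$, then $H(z_k)\preceq4H(y)$ by (4), and so $y\in E(z_k,3r/4)$. By maximality, the ellipsoids $E(z_k,3r/4)$ cover $\{y\in B:h(y)>12\eta\}$.

We have $I\preceq H\preceq C\tau^{-2}I$, and the coefficients of $\ell^y$ are bounded. Round the centers, matrices and coefficients to multiples of $c\tau^2$. This gives ellipsoids $E_k$ with
$$E(z_k,3r/4)\subset E_k\subset E(z_k,r),$$
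and affine functions within $\eta$ of $\ell^{z_k}$ on $B$, all drawn from a fixed list of size $(C/\tau)^C$.

Define $\tilde h$ by the $k$-th rounded affine function on $E_k\setminus\bigcup_{j<k}E_j$, and by zero elsewhere. Then $|h-\tilde h|\le12\eta$ on $B$, and there are at most $(C/\tau)^{CM}$ possible functions $\tilde h$. Take $\tau=c\delta/\log(e/\delta)$ and use $1+d/2\le d$. ∎

## 5. The upper bound in Theorem 1

Let $\varepsilon$ be the power of two in $(\varepsilon_n/2,\varepsilon_n]$, and let $S=\{1,\frac12,\dots,\varepsilon\}$. The definition of $\varepsilon_n$ gives
$$
\delta^{(3-d)/4}n^{-1/2}\le C\varepsilon\qquad\text{for all }\delta\in S. \tag{5}
$$

**Lemma 9.** *With probability at least $1-1/n$, the following holds for all $s\in S$, $h\in\mathcal D_s$ and $M\ge1$. If $(Q+Q_n)(h\ne0)\le Ms$, then*
$$|(Q_n-Q)h|\le CMs\,\varepsilon(\log n)^{1+d/2}.$$

*Proof.* For $\delta\in S$ with $\delta\le s$, take an approximant $\tilde h$ from Lemma 8 and put $h_\delta=\operatorname{sign}(\tilde h)(|\tilde h|-\delta)_+$. Put $h_{2s}=0$. Then $\|h-h_\delta\|_\infty\le2\delta$, and $h_\delta$ vanishes wherever $h$ does.

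The increment $D=h_\delta-h_{2\delta}$ is bounded by $6\delta$. It belongs to a deterministic family of log-cardinality at most
$$N_{s,\delta}=C\sqrt s\,\delta^{-d/2}(\log n)^d\ge C\log n .$$
By Bernstein's inequality and a union bound, with probability at least $1-1/n$ all these increments satisfy
$$
|(Q_n-Q)D|\le C\sqrt{Q(D^2)N_{s,\delta}/n}+C\delta N_{s,\delta}/n .
$$
We have $Q(D^2)\le36\delta^2Ms$, and trivially $|(Q_n-Q)D|\le6\delta Ms$. Use the trivial bound when $N_{s,\delta}/n>Ms$. In either case, since $\delta\le s$,
$$
|(Q_n-Q)D|\le C\delta\sqrt{MsN_{s,\delta}/n}\le C\sqrt M\,s\,\delta^{(3-d)/4}n^{-1/2}(\log n)^{d/2}.
$$
Sum over $\delta$ using (5). The remainder satisfies $|(Q_n-Q)(h-h_\varepsilon)|\le2\varepsilon Ms$. ∎

Work on the event of Lemma 9. For $0<t<1$ put
$$q^t=(1-t)Q+tQ_n,\qquad\kappa=\min(t,1-t).$$
Then $q^t$ has positive entries and $Q+Q_n\le q^t/\kappa$. Let $\psi^t$ be the solution of $G(\psi^t)=q^t$ with sum zero, and let $L_t$ be the differential of $G$ there. By the inverse function theorem, $\psi^t$ is $C^1$ in $t$ and $L_t\dot\psi^t=Q_n-Q$.

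Suppose that $\|g\|_\infty\le1$ and $\|L_tg\|_1\le1$. Apply Lemma 6 at $\psi^t$ and write
$$g=(g-\gamma^\varepsilon)+\sum_{s\in S}(\gamma^s-\gamma^{2s}).$$
The first term is bounded by 2 and is supported on a set of $(Q+Q_n)$-mass at most $2\varepsilon/\kappa$. To the other terms apply Lemmas 7 and 9 with $M=6/\kappa$. We obtain
$$
|(Q_n-Q)g|\le C\kappa^{-1}\varepsilon(\log n)^{2+d/2}. \tag{6}
$$
This holds simultaneously for all $t$ and all such $g$, so $g$ may depend on the sample.

Now let $F$ be admissible, and set $I(t)=\int_\Omega F\cdot T_{P,q^t}$. This function is continuous on $[0,1]$, and on $(0,1)$ it equals $-\int_\Omega\phi_{\psi^t}\operatorname{div}F$. Let $g^t$ be given by Lemma 5 at $\psi^t$. By symmetry of $L_t$,
$$
I'(t)=\sum_i\dot\psi_i^t\int_{V_i(\psi^t)}\operatorname{div}F=\langle\dot\psi^t,L_tg^t\rangle=(Q_n-Q)g^t .
$$

Truncate $g^t$ to $[-b,b]$. By Lemma 5, the discarded part contributes at most $C\kappa^{-1}e^{-cb}$ to $|I'(t)|$. We use two choices of $b$.

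- If $\kappa\ge1/n$, take $b=C\log n$. By (1), the truncation divided by $b$ satisfies the hypotheses of (6). So $|I'(t)|\le C\kappa^{-1}\varepsilon(\log n)^{3+d/2}$.
- If $\kappa<1/n$, take $b=C\log(1/\kappa)$. The truncation contributes at most $2b$, so $|I'(t)|\le C\log(1/\kappa)$.

Integrating gives $|I(1)-I(0)|\le C\varepsilon(\log n)^{4+d/2}$ for every admissible $F$. Lemma 4 then gives
$$\|T_{P,Q_n}-T_{P,Q}\|_{L^2(P)}^2\le C\varepsilon(\log n)^{4+d/2}.$$
On the complementary event, which has probability at most $1/n$, the loss is at most 4. This proves the upper bound. ∎

## 6. The lower bound in Theorem 1

Let $P\in\mathcal P_\Lambda$ be arbitrary.

For the bound $n^{-1/2}$ we argue as in [PDN]. Take two potentials $(x_1-a)_+$, with $P(x_1>a)$ equal to $1/2$ and to $1/2+c/\sqrt n$. The two sample laws are at total variation distance at most $1/2$. The two maps are at squared distance $c/\sqrt n$. Le Cam's two-point lemma applies.

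For the bound $n^{-2/(d+1)}$ we adapt the cap construction from the estimation of convex sets [KT]. After a translation, $2rB\subset\Omega$ for some $r>0$. For a unit vector $e$ and small $\tau$, let
$$
\phi_0(x)=(|x|-r)_+,\qquad\ell_e(x)=\tfrac12(x\cdot e-r+\tau),\qquad A_e=\{\ell_e>\phi_0\}.
$$
Then
$$
\{|x|\le r,\ x\cdot e>r-\tau\}\subset A_e\subset\{|x|<r+\tau,\ x\cdot e>r-\tau\}.
$$
So $P(A_e)\asymp\tau^{(d+1)/2}$, and $A_e$ lies within distance $C\sqrt\tau$ of $re$. Choose $M\asymp\tau^{-(d-1)/2}$ directions $e_j$ for which the sets $A_{e_j}$ are disjoint.

For $J\subset\{1,\dots,M\}$, consider the convex 1-Lipschitz potential $\max(\phi_0,\max_{j\in J}\ell_{e_j})$. Adding $j$ to $J$ changes the gradient only on $A_{e_j}$, where it changes by at least $1/2$. It changes the target by at most $P(A_{e_j})$ in total variation.

Take $\tau=cn^{-2/(d+1)}$, so that $P(A_{e_j})\le1/(2n)$. Assouad's lemma gives $\mathcal R_n(P)\ge c\sum_jP(A_{e_j})\ge c\tau$. ∎

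## 7. Proofs of Theorem 2(a) and Corollary 3

We need an oscillation estimate of the kind used in [CDM, M, CPP]. If $\phi$ is convex and 1-Lipschitz on $\mathbb R^d$, then
$$
\int_\Omega\operatorname{diam}\partial\phi(x+rB)\,dx\le Cr. \tag{7}
$$
This is trivial for $r\ge1$. For $r<1$, the subgradients of a convex function $v$ on $x+rB$ are bounded by $Cr^{-d-1}\int_{x+4rB}|v|$. Apply this to $\phi$ minus a suitable affine function, and use the Poincaré inequality twice. This bounds the integrand by $Cr^{1-d}\Delta\phi(x+4rB)$. Fubini's theorem and $\Delta\phi(\Omega+4B)\le C$ give (7).

**Proposition 10.** *Let $P\in\mathcal P_\Lambda$, $\nu\in\mathcal Q$ and $\rho>0$. For $j=1,2$, let $\mu_j$ satisfy $W_\infty(\mu_j,P)\le\rho$. Let $\phi_j$ be convex and 1-Lipschitz on $\mathbb R^d$, and suppose that the graph of $\partial\phi_j$ supports a coupling of $\mu_j$ and $\nu$. Then*
$$\|\nabla\phi_1-\nabla\phi_2\|_{L^1(P)}\le C\rho .$$

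*Proof.* In this proof, conjugates are taken over $\mathbb R^d$. By gluing couplings, construct $X\sim P$, $X_j\sim\mu_j$ and $Y\sim\nu$ such that $|X_j-X|\le\rho$ and $Y\in\partial\phi_1(X_1)$. Put
$$u=\phi_2-\phi_1,\qquad m=\mathbb E|\nabla u(X)|,\qquad\omega=\sum_{j=1}^2\operatorname{diam}\partial\phi_j(X+5\rho B).$$
By (7), $\mathbb E\omega\le C\rho$. Consider
$$
\Gamma=\phi_2(X_1)+\phi_2^*(Y)-X_1\cdot Y=u(X_1)+(\phi_2^*-\phi_1^*)(Y).
$$

Whenever $y\in\partial\phi_2(x)$, we have $(\phi_2^*-\phi_1^*)(y)\le-u(x)$. Integrating this against the coupling for $\phi_2$ gives
$$\mathbb E\Gamma\le\mathbb E[u(X_1)-u(X_2)]\le2\rho(m+\mathbb E\omega).$$

For a lower bound, choose a unit vector $e$ with $-e\cdot\nabla u(X)=|\nabla u(X)|$. Put $x'=X_1+4\rho e$, and take $\xi\in\partial\phi_2(x')$. Since $\phi_2^*(Y)\ge x'\cdot Y-\phi_2(x')$,
$$\Gamma\ge4\rho\,e\cdot(Y-\xi)\ge4\rho\,(|\nabla u(X)|-\omega).$$
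Combining the two bounds yields $m\le3\,\mathbb E\omega\le C\rho$. ∎

By [GS, Theorem 1.1], $\mathbb EW_\infty(P_n,P)\le Cn^{-1/d}(\log n)^{3/4}$ uniformly over $P\in\mathcal P_\Lambda$. For maps with values in $B$, the squared $L^2$ distance is at most twice the $L^1$ distance.

For Theorem 2(a), realize $Y_i=T_{P,Q}(X_i')$ with $X_i'\sim P$ i.i.d. Apply Proposition 10 with $\nu=Q_n$, with $\mu_1$ the empirical measure of the $X_i'$, and with $\phi_1$ the true potential. Take $\mu_2=P_n$ for $\hat T_{n,n}$, and $\mu_2=P$ for $T_{P,Q_n}$.

For Corollary 3, apply Proposition 10 with $\nu=Q_n$, $\mu_1=P$ and $\mu_2=P_{n'}$, and combine it with Theorem 1. ∎

## 8. Proof of Theorem 2(b)

We build two families of maps whose surfaces of discontinuity differ by about $n^{-1/d}/\log n$. Small cells of random size, together with an oscillating source density, compensate exactly for the displaced mass. The families then differ only in the parity of hidden integers. Moment matching, as in [LNS], shows that the sample cannot detect this parity.

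Let $n$ be large, and let $m$ be an even integer in $[n^{1/d},2n^{1/d}]$. Put
$$h=1/m,\qquad K=2d\lceil\log n\rceil,\qquad a=h/(8K),\qquad\tau=c_0a,$$
where $c_0\le1/4$ is a small constant. All gradients below have norm at most $2\sqrt d$. Dividing the potentials by $2\sqrt d$ puts the targets in $\mathcal Q$ and changes only constants.

**Step 1: two polyhedral potentials.** Let $f(t)=h\sum_{j=1}^{m-1}(t-jh)_+$. Let $e(t)$ be $f(t+\tau)-f(t)$ minus its mean over $[0,1]$. On $[0,1]$ we have $e(t)=\tau(t-\frac12+O(h))$. Hence $|e|\le\tau$ there, and $\int_0^1|e|\ge\tau/8$.

For $\theta\in\{0,1\}$ define
$$
\phi^\theta(x)=\sum_{l=1}^df(x_l)-h\big(x_2-\tfrac12\big)_++\big(x_2-\tfrac12+\theta e(x_1)\big)_+ .
$$
This function is convex. The subtracted term cancels one term of $f(x_2)$. The sum of $f(x_1)$ and the last term equals $\max\{f(x_1),\,f(x_1+\theta\tau)+x_2+\text{const}\}$.

Both potentials have the same $m^d$ slopes on $\Omega$. Let $W_i^\theta$ be the corresponding cells. The $W_i^0$ are the grid cubes of side $h$. To obtain the $W_i^1$, replace the wall $x_2=\frac12$ by $x_2=\frac12-e(x_1)$, and above it move each interior wall $x_1=jh$ to $x_1=jh-\tau$.

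Let $D^\theta=\{x\in\Omega:x_2>\frac12-\theta e(x_1)\}$. Almost everywhere,
$$
\partial_2\phi^\theta\ge1\text{ on }D^\theta,\qquad\partial_2\phi^\theta\le\tfrac12\text{ off }D^\theta. \tag{8}
$$
Also $|D^0\triangle D^1|\ge\tau/8$.

**Step 2: routing the displaced mass.** Put $\Delta_i=|W_i^1|-h^d$. Let $Z$ be the set of interior grid vertices $z$ with $z_2\ne\frac12$. Write $z\sim i$ if $z\in Z$ is a vertex of $W_i^0$. We claim that there are numbers $J_{z,i}$, indexed by the pairs $z\sim i$, such that
$$
\sum_{i\sim z}J_{z,i}=0,\qquad\sum_{z\sim i}J_{z,i}=\Delta_i,\qquad|J_{z,i}|\le C\tau h^{d-1}. \tag{9}
$$

Fix the grid indices in coordinates $3,\dots,d$, and fix one side of the wall $x_2=\frac12$. The corresponding $\Delta_i$ form an array with $m$ columns and $m/2$ rows. Its sum is zero because $\int_0^1e=0$. Its entries are $O(\tau h^{d-1})$. They vanish outside the first column, the last column and the row next to the wall.

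Spread each original entry of the first and last columns evenly along its row. Spread every other original entry evenly along its column. All entries are now $O(\tau h^d)$. Next average along each row, and then along each column. The array is now zero. In total, a signed mass $O(\tau h^{d-1})$ has crossed each face between neighboring cubes.

Two such neighbors $i,i'$ share a vertex $z\in Z$. If mass $t$ was moved from $i$ to $i'$, add $t$ to $J_{z,i}$ and $-t$ to $J_{z,i'}$. This proves (9).

**Step 3: small cells of variable size.** For $z\in Z$, let $z^\theta=z-(\theta\tau,0,\dots,0)$ if $z_2>\frac12$, and $z^\theta=z$ otherwise. On the box $|x-z^\theta|_\infty\le h/2$,
$$\phi^\theta(x)=\ell_z^\theta(x)+\tfrac h2|x-z^\theta|_1,$$
where $\ell_z^\theta$ is affine with slope independent of $\theta$.

Put $r_j=h/8+ja$ for $0\le j\le K$, so that $r_j\le h/4$. For $k\in\{0,\dots,K\}^Z$ define
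$$
\phi^{\theta,k}=\max\Big\{\phi^\theta,\ \max_{z\in Z}\big(\ell_z^\theta+\tfrac h2r_{k_z}\big)\Big\}.
$$
By convexity, the new affine function at $z$ exceeds $\phi^\theta$ exactly on the open $\ell^1$ ball with center $z^\theta$ and radius $r_{k_z}$. These balls are disjoint. The ball at $z$ removes a corner of volume $r_{k_z}^d/d!$ from each $W_i^\theta$ with $i\sim z$.

The set of slopes of $\phi^{\theta,k}$ does not depend on $(\theta,k)$. Each new slope is an average of old slopes from one side of the wall, so (8) also holds for $\phi^{\theta,k}$.

**Step 4: the source.** For $z\sim i$ and $1\le j\le K$, let
$$
S_{z,i,j}=\{x\in W_i^0:\ |x_1-z_1|>\tau,\ \ r_{j-1}+\tau<|x-z|_1<r_j-\tau\}.
$$
These sets are disjoint up to null sets, and each has volume at least $cah^{d-1}$, with $c$ independent of $c_0$. For both values of $\theta$, the set $S_{z,i,j}$ lies in $W_i^\theta$. It lies inside the ball at $z$ if $j\le k_z$, and outside all the balls otherwise. Define
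$$
p=1+\sum_{z\sim i}\sum_{j=1}^K(-1)^{j+1}J_{z,i}\frac{\mathbf 1_{S_{z,i,j}}}{|S_{z,i,j}|}.
$$
By (9), $|p-1|\le C\tau/a=Cc_0$. Since $K$ is even, $p$ has integral $|W_i^\theta|$ over each $W_i^\theta$. So for small $c_0$ it defines a measure $P\in\mathcal P_\Lambda$, which does not depend on $(\theta,k)$.

The corner cut from $W_i^\theta$ at $z$ has $P$-mass $r_{k_z}^d/d!+J_{z,i}\mathbf 1\{k_z\text{ odd}\}$. Suppose that **every $k_z$ has parity $\theta$**. By (9), the ball at $z$ and the remainder of $W_i^\theta$ then have $P$-masses
$$
\frac{2^dr_{k_z}^d}{d!}\qquad\text{and}\qquad h^d-\sum_{z\sim i}\frac{r_{k_z}^d}{d!}. \tag{10}
$$
These are the masses of the atoms of $(\nabla\phi^{\theta,k})_\#P$. They are given by the same polynomials in $k$ for both values of $\theta$.

**Step 5: parity cannot be detected.** Under hypothesis $\theta$, draw the $k_z$ independently from the law $\mathrm{Bin}(K,\frac12)$ conditioned to have parity $\theta$. Then draw $n$ samples from $(\nabla\phi^{\theta,k})_\#P$. The two conditioned binomial laws have the same moments of every order $l<K$, because $\sum_j(-1)^j\binom Kjj^l=0$.

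Say that an atom is *near $z$* if it corresponds to the ball at $z$ or to a cell $i\sim z$. Only these atoms have masses that depend on $k_z$, and their total mass is at most $Ch^d\le C/n$. Call a sample sequence *sparse* if, for every $z$, fewer than $K/d$ observations are near $z$.

By (10), the likelihood of a sparse sequence is a polynomial of degree less than $K$ in each $k_z$, and it is the same polynomial under both hypotheses. So every sparse sequence has the same probability under both hypotheses. The probability that the sample is not sparse is at most
$$m^d\binom n{K/d}(C/n)^{K/d}\le2^dn\,\frac{C^{K/d}}{(K/d)!}\longrightarrow0 .$$
The two laws of the sample are therefore at total variation distance at most $1/2$ for large $n$.

Given any estimator $\hat T$, let $\hat D$ be the set where its second coordinate exceeds $3/4$. By (8), its loss under hypothesis $\theta$ is at least $c|\hat D\triangle D^\theta|$. Moreover,
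$$|\hat D\triangle D^0|+|\hat D\triangle D^1|\ge|D^0\triangle D^1|\ge\tau/8 .$$
Integrating against the minimum of the two sample laws gives $\mathcal R_n(P)\ge c\tau\ge cn^{-1/d}/\log n$. ∎

## References

- [AFM] S. Arya, G. da Fonseca, D. Mount. Optimal area-sensitive bounds for polytope approximation. *SoCG*, 2012.
- [BE] S. Bubeck, R. Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. *COLT*, 2015.
- [BMW] S. Balakrishnan, T. Manole, L. Wasserman. Statistical inference for optimal transport maps: recent advances and perspectives. arXiv:2506.19025.
- [CDM] G. Carlier, A. Delalande, Q. Mérigot. Quantitative stability of the pushforward operation by an optimal transport map. *Found. Comput. Math.*, 2025.
- [CPP] E. Cazelles, E. Pauwels, L. Portales. Statistical estimation of Monge transport maps via Brenier potentials. arXiv:2604.22366.
- [CRLVP] L. Chizat, P. Roussillon, F. Léger, F.-X. Vialard, G. Peyré. Faster Wasserstein distance estimation with the Sinkhorn divergence. *NeurIPS*, 2020.
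- [DM] A. Delalande, Q. Mérigot. Quantitative stability of optimal transport maps under variations of the target measure. *Duke Math. J.* 172, 2023.
- [DNP] V. Divol, J. Niles-Weed, A.-A. Pooladian. Optimal transport map estimation in general function spaces. arXiv:2212.03722.
- [GMS] A. González-Sanz, G. Mordant, S. Sheng. Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649.
- [GS] N. García Trillos, D. Slepčev. On the rate of convergence of empirical measures in ∞-transportation distance. *Canad. J. Math.* 67, 2015.
- [HR] J.-C. Hütter, P. Rigollet. Minimax estimation of smooth optimal transport maps. *Ann. Statist.* 49, 2021.
- [KMT] J. Kitagawa, Q. Mérigot, B. Thibert. Convergence of a Newton algorithm for semi-discrete optimal transport. *J. Eur. Math. Soc.* 21, 2019.
- [KT] A. Korostelev, A. Tsybakov. *Minimax Theory of Image Reconstruction*. Springer, 1993.
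- [LM] C. Letrouit, T. Manole. Sharp stability of Brenier potentials and its link to Poincaré inequalities. arXiv:2610.37659.
- [LNS] O. Lepski, A. Nemirovski, V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113, 1999.
- [M] Q. Mérigot. Sharp stability of Brenier maps via quantitative regularity of potentials. Preprint, 2026.
- [MBNW] T. Manole, S. Balakrishnan, J. Niles-Weed, L. Wasserman. Plugin estimation of smooth optimal transport maps. *Ann. Statist.* 52, 2024.
- [MDC] Q. Mérigot, A. Delalande, F. Chazal. Quantitative stability of optimal transport maps and linearization of the 2-Wasserstein space. *AISTATS*, 2020.
- [NN] Y. Nesterov, A. Nemirovskii. *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM, 1994.
- [O] OpenAI. Sharp one-third stability of Brenier maps. Preprint, github.com/openai/math, 2026.
- [PDN] A.-A. Pooladian, V. Divol, J. Niles-Weed. Minimax estimation of discontinuous optimal transport maps: the semi-discrete case. arXiv:2301.11302.
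- [R] Y. Ruan. Sharp potential and Brenier map $W_2$-stability for log-concave sources. arXiv:2610.39272.
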